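# The Hamilton–Jacobi formula for spin glasses with an arbitrary reference measure

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mourrat showed that the Parisi formula for Ising and spherical spins is the solution of a Hamilton–Jacobi equation, and conjectured the same for general reference measures. We determine the free energy for every reference measure, with vector spins and without convexity. After cutting the configuration space into a bounded number of pieces, it is the minimum of the Hamilton–Jacobi solutions of the pieces. For scalar spins, we prove Mourrat's conjecture when the limiting initial condition is differentiable, and disprove it in general. We also disprove the Hamilton–Jacobi conjecture for non-convex models with i.i.d. spins.

## 1. Introduction

### 1.1 Setting

Fix $D\ge1$. For matrices write $a\cdot b=\operatorname{tr}(ab^\top)$ and $|a|^2=a\cdot a$. Let
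$$B_N=\{\sigma\in\mathbb R^{D\times N}:|\sigma|^2\le N\},\qquad R(\sigma,\sigma')=\sigma\sigma'^\top/N .$$
Let $\xi(a)=\sum_{p\ge1}\mathsf C_p\cdot a^{\otimes p}$, where the $\mathsf C_p$ are positive semidefinite and $\sum_p|\mathsf C_p|r^p<\infty$ for all $r>0$. Put $\|\xi\|=\sum_p|\mathsf C_p|$. No convexity is assumed. Let $H_N$ be the centered Gaussian field with covariance $N\xi(R(\sigma,\sigma'))$.

Let $\mathcal Q$ be the cone of right-continuous nondecreasing paths from $[0,1)$ to the positive semidefinite $D\times D$ matrices, and let $\mathcal Q_r=\mathcal Q\cap L^r$. When $D=1$, we identify a probability measure on $\mathbb R_+$ with its quantile function in $\mathcal Q$.

Let $P$ be a nonzero finite Borel measure on $B_N$. For a step path $q=\sum_{l=0}^kq_l\mathbf 1_{[\zeta_l,\zeta_{l+1})}$, the enriched free energy is
$$F_P(t,q)=-\frac1N\mathbb E\log\int\sum_{\alpha\in\mathbb N^k}v_\alpha\, e^{\sqrt{2t}H_N(\sigma)-Nt\xi(R(\sigma,\sigma))+\sum_{l}(\sqrt{2(q_l-q_{l-1})}\,z_{\alpha|l})\cdot\sigma-q_k\cdot\sigma\sigma^\top}dP(\sigma).$$
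Here $q_{-1}=0$, $(v_\alpha)$ is the Poisson–Dirichlet cascade with parameters $(\zeta_l)$, and the $z$'s are independent standard Gaussian matrices. Set $\psi_P=F_P(0,\cdot)$.

The following facts are standard [M1, CM1]. The function $F_P$ extends to $\mathbb R_+\times\mathcal Q_1$, with
$$|F_P(t,q)-F_P(t',q')|\le\|\xi\||t-t'|+\|q-q'\|_1,\qquad F_P\ge F_P(0,0)=-\tfrac1N\log P(B_N).\tag{1}$$
Also, $\psi_P$ is *increasing*: $\psi_P(q)\ge\psi_P(q')$ whenever $\int(q-q')\cdot p\ge0$ for all $p\in\mathcal Q_2$.

The Hamilton–Jacobi equation is
$$\partial_tf-\int_0^1\xi(\nabla f)=0\quad\text{on }\mathbb R_+\times\mathcal Q_2,\tag{2}$$
where $\nabla$ is the $L^2$ gradient. We use the viscosity solutions of Chen and Xia [CX, Theorem 1.1 and Section 4]. There the nonlinearity is replaced by a Lipschitz function $\mathsf H$ on $L^2$ that equals $\int\xi(p)$ on $\mathcal P=\{p\in\mathcal Q:\|p\|_\infty\le1\}$. The viscosity inequalities hold at all local extrema relative to $(0,\infty)\times\mathcal Q_2$, and any function with a locally Lipschitz differential is a test function.

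By [CX], every increasing $\psi$ that is 1-Lipschitz in $L^1$ is the initial condition of a unique Lipschitz viscosity solution, which is also the limit of the finite-dimensional approximations of (2). We denote it by $S_t\psi(q)$. For the zero measure we set $F=\psi=S_t\psi=+\infty$.

When $D=1$, the solution is given by the Hopf–Lax formula
$$S_t\psi(q)=\sup_{q'\in\mathcal Q_1}\Big\{\psi(q')-t\int_0^1\xi^\#\Big(\frac{q'-q}t\Big)\Big\},\qquad \xi^\#(s)=\sup_{0\le r\le1}(rs-\xi(r)).\tag{3}$$
Since $\xi^\#$ has slope one on $[\xi'(1),\infty)$, replacing $q'$ by $\min(q',q+t\xi'(1))$ does not decrease the expression in braces. We may therefore restrict to $q'\le q+t\xi'(1)$. This also shows that (3) agrees with the definition in [M1], which uses the supremum over all $r\ge0$. For $D=1$ the reader may take (3) as the definition, since Lemma 1 is proved for both notions.

### 1.2 Previous results

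Mourrat [M1, Theorem 1.1] recast the Parisi formula of Guerra, Talagrand and Panchenko as $\lim F_{P_N}(t,0)=S_t\psi(0)$, where $\psi=\lim\psi_{P_N}$. There $D=1$ and $P_N$ is uniform on the hypercube or the sphere. Two conjectures grew from this.

**Conjecture A** [M1, Conjecture 2.5]. Let $D=1$, and let $P_N$ be any probability measures on $B_N$ with $\psi_{P_N}\to\psi$ pointwise. Then $F_{P_N}(t,q)\to S_t\psi(q)$.

**Conjecture B** (see [CHI, Conjecture 1.2]). For every $D$, $\xi$ and probability measure $\mu$ on $B_1$, we have $F_{\mu^{\otimes N}}(t,0)\to S_t\psi_\mu(0)$.

Mourrat and Panchenko [MP] proved Conjecture A for product measures. In Conjecture B, the bound $\liminf F\ge S_t\psi$ is due to Mourrat [M2]. Equality is known for convex $\xi$ [CM1] and for multi-species models with centered Ising spins [CIM]. The analogue for multi-species spherical models is in [CM2].

The strongest results build on a log-concavity argument of Aronow and Lopatto [AL]. Ho [Ho] proved that the limit exists for i.i.d. vector spins. Boursier and Mourrat [BM] identified it for multi-species Ising models with external fields, and Chen [C] treated spherical vector spins. Chen, Ho and Issa [CHI] identified it for all i.i.d. vector spins, as a minimum over empirical measures of an entropy plus a solution of (2). They state that Conjecture B remains open.

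All these identifications use the product structure or the symmetries of the reference measure.

### 1.3 New results

Let $\Omega_T=\{(t,q)\in[0,T]\times\mathcal Q_2:\|q\|_2\le T\}$. Write $P|A$ for the unnormalized restriction of $P$ to $A$.

**Theorem 1 (all reference measures).**

(a) *For all $\varepsilon,T>0$ there are $M$ and $N_0$, depending only on $\varepsilon,T,\xi,D$, with the following property. For every $N\ge N_0$ and every probability measure $P$ on $B_N$, there is a Borel partition $\mathcal A$ of $B_N$ into at most $M$ sets such that*
$$\sup_{(t,q)\in\Omega_T}\Big|F_P(t,q)-\min_{A\in\mathcal A}S_t\psi_{P|A}(q)\Big|\le\varepsilon .$$
*Moreover, each $A\in\mathcal A$ with $P(A)>e^{-N/\varepsilon}$ satisfies $|F_{P|A}(t,q)-S_t\psi_{P|A}(q)|\le\varepsilon$ on $\Omega_T$.*

(b) *Let $M_N\to\infty$ with $\log M_N=o(N)$. Uniformly over probability measures $P$ on $B_N$ and $(t,q)\in\Omega_T$,*
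$$F_P(t,q)=\sup_{|\mathcal A|\le M_N}\ \min_{A\in\mathcal A}S_t\psi_{P|A}(q)+o(1),$$
*where the supremum is over Borel partitions of $B_N$.*

Any deterministic energy or hard constraint can be absorbed into $P$. In the same way, one can remove the correction $-Nt\xi(R(\sigma,\sigma))$.

**Theorem 2 (Conjecture A).** *Let $D=1$, and let $\xi(r)=\sum_{p\ge2}\beta_pr^p$ be nonzero, with $\beta_p\ge0$.*

(a) *Suppose that $\psi_{P_N}\to\psi$ pointwise. Suppose also that, for every finite $E\subset\mathbb R_+$, the function $\psi$ is differentiable on the open simplex of probability measures with support $E$. Then $F_{P_N}(t,q)\to S_t\psi(q)$ for all $t\ge0$ and $q\in\mathcal Q_1$.*

(b) *For every $0<t<\xi(1)/(2\xi'(1)^2)$, there are probability measures $P_N,P_N'$ on $\{-1,1\}^N$ such that $\psi_{P_N}$ and $\psi_{P_N'}$ have the same limit, but*
$$\limsup_N F_{P'_N}(t,0)<\lim_N F_{P_N}(t,0).$$
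*So Conjecture A is false, and no formula involving only $\psi$ and $\xi$ can replace it.*

**Theorem 3 (Conjecture B is false).** *There are $D$, a quadratic $\xi$, a finitely supported probability measure $\mu$ on $B_1$ with independent coordinates, and $t>0$, such that*
$$F_{\mu^{\otimes N}}(t,0)\ge S_t\psi_\mu(0)+1\qquad\text{for every }N.$$

**Method.** As in [AL, Ho, BM, CHI], we use that the Gaussian variables have a log-concave law conditionally on a sampled configuration. In [AL, BM, CHI], the conditioning is then removed by a transitive symmetry. Our main new step, Lemma 4, needs no symmetry. It shows that if concentration fails, the space can be cut into two sets, each of which has a strictly smaller log-partition function at some nearby cascade parameters. As in Szemerédi's regularity lemma, this can happen only a bounded number of times.

Below, $C$ denotes constants depending only on $D$ and $\xi$.

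## 2. Comparison with approximate classical solutions

Call $u:\mathbb R_+\times\mathcal Q_2\to\mathbb R$ *admissible* if it is Lipschitz, has a locally Lipschitz differential for $t>0$, and satisfies $\nabla u\in\mathcal P$. For $t>0$, put $\operatorname{Res}u=\partial_tu-\int\xi(\nabla u)$.

**Lemma 1.** *For every $T$ there is $T'\ge T$ with the following property. Let $f$ be a Lipschitz viscosity solution of (2), or be given by (3). Let $u$ be admissible and $\varepsilon\ge0$.*

*If $\operatorname{Res}u\ge-\varepsilon$ on $\Omega_{T'}$ and $u(0,q)\ge f(0,q)-\varepsilon$ for $\|q\|_2\le T'$, then $u\ge f-(1+T)\varepsilon$ on $\Omega_T$.*

*If $\operatorname{Res}u\le\varepsilon$ and $u(0,\cdot)\le f(0,\cdot)+\varepsilon$ on the same sets, then $u\le f+(1+T)\varepsilon$ on $\Omega_T$.*

*Proof for viscosity solutions.* Let $\ell$ be the Lipschitz constant of $\mathsf H$, and let $T'=T+2+\ell T$. Take a smooth nondecreasing $\vartheta$ that vanishes on $(-\infty,T'-1]$ and satisfies $\vartheta(T')>\sup_{\Omega_{T'}}|f-u|$.

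Suppose the first assertion fails. Then, for small $\alpha>0$, the function
$$f-\phi,\qquad\phi=u+\varepsilon(1+t)+\frac\alpha{T-t}+\vartheta\Big(\sqrt{1+\|q\|_2^2}+\ell t\Big),$$
has a positive supremum on $\{t<T,\ \|q\|_2\le T'\}$. It is nonpositive when $t=0$ or $\|q\|_2=T'$, and tends to $-\infty$ as $t\to T$.

By Stegall's variational principle, after adding an arbitrarily small linear functional to $\phi$, the supremum is attained at a point with $0<t<T$ and $\|q\|_2<T'$. But before this perturbation,
$$\partial_t\phi-\mathsf H(\nabla\phi)\ge\operatorname{Res}u+\varepsilon+\alpha/T^2+\ell\vartheta'-\ell\vartheta'\ge\alpha/T^2 .$$
This contradicts the subsolution property. The second assertion is symmetric.

*Proof for (3).* Take $T'=T+T\xi'(1)$. If $q'\le q+t\xi'(1)$, then
$$\frac d{ds}u\Big(t-s,\,q+s\frac{q'-q}t\Big)\le\varepsilon+\int\xi^\#\Big(\frac{q'-q}t\Big).$$
Integrating over $s\in[0,t]$ gives the first assertion.

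For the second, solve $\dot q_s=\xi'(\nabla u(t-s,q_s))$ with $q_0=q$. The vector field is bounded, locally Lipschitz for $s<t$, and takes values in $\mathcal Q_2$. So Picard iteration gives a solution in $\mathcal Q_2$. Along it, $\frac d{ds}u(t-s,q_s)\ge-\varepsilon+\int\xi^\#(\dot q_s)$. Integrate, apply Jensen's inequality, and take $q'=q_t$ in (3). ∎

## 3. The tilted measure

In this section $\xi$ is a polynomial. Then $H_N(\sigma)=g\cdot\Psi(\sigma)$, where $g$ is a finite-dimensional standard Gaussian vector and $\Psi(\sigma)=(N^{(1-p)/2}\mathsf C_p^{1/2}\sigma^{\otimes p})_p$.

Fix $t\ge0$, positive definite matrices $\delta_1,\dots,\delta_n$, and exponents $0<\zeta_1<\dots<\zeta_{n+1}=1$. Put $w_l=\zeta_{l+1}-\zeta_l$ and $a_l=\sqrt{2\delta_l}$.

Let $\omega=(\omega_1,\dots,\omega_n)$, where $\omega_1=(g,z_1)$, $\omega_l=z_l$ for $l\ge2$, and $z_l\in\mathbb R^{D\times N}$. We write $\gamma$ for the standard Gaussian measure in any dimension. Define
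$$v(\sigma)=(\sqrt{2t}\,\Psi(\sigma),a_1\sigma,\dots,a_n\sigma),\qquad X_{n+1}=\omega\cdot v(\sigma)-\tfrac12|v(\sigma)|^2,$$
$$X_n=\log\int e^{X_{n+1}}dP(\sigma),\qquad X_{l-1}=\zeta_l^{-1}\log\int e^{\zeta_lX_l}d\gamma(\omega_l),\qquad\Lambda_P=X_0 .$$
This is the usual cascade recursion [M1, Lemma 2.2], except that the outermost level, which contains the disorder, has a positive exponent.

Set
$$L_l=\sum_{j=1}^l\zeta_j(X_j-X_{j-1})=\zeta_lX_l-\sum_{j=1}^{l-1}w_jX_j-\zeta_1X_0 .$$
Then $\pi=e^{L_{n+1}}\,\gamma\otimes P$ is a probability measure. Its marginal $\pi_l$ on $(\omega_1,\dots,\omega_l)$ has density $e^{L_l}$ with respect to $\gamma$.

In Sections 3–5, $\mathbb E$ is expectation under $\pi$, and $\mathcal F_l$ is generated by $\omega_1,\dots,\omega_l$. Let $R_l$ be the overlap of two conditionally independent copies of $\sigma$ given $\mathcal F_l$. Put
$$m_l=\mathbb E[\sigma|\mathcal F_l],\qquad\bar R_l=\frac{m_lm_l^\top}N,\qquad p_l=\mathbb E\bar R_l,\qquad d_l=\frac{\mathbb E|m_l-m_{l-1}|^2}N .$$
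Since $(m_l)$ is a martingale, $(p_l)$ is nondecreasing, $d_l=\operatorname{tr}(p_l-p_{l-1})$, and $\sum_{l=2}^nd_l\le1$.

**Conditional concentration.** Let $V\ge\max(1,\,2t\|\xi\|+2|\sum_l\delta_l|)$, so that $|v|^2\le VN$. By backward induction, each $X_l$ with $1\le l\le n$ is smooth and convex in $(\omega_1,\dots,\omega_l)$. Its gradient consists of the corresponding coordinates of $\mathbb E[v(\sigma)|\mathcal F_l]$. Hence $L_l$ is $2\sqrt{VN}$-Lipschitz in $\omega$.

Given $\sigma$, the density of $\omega$ is proportional to
$$\exp\Big(-\tfrac12|\omega-v(\sigma)|^2-\sum_{j=1}^nw_jX_j(\omega)\Big).\tag{4}$$
This density is 1-strongly log-concave. Put $b_l(\sigma)=\mathbb E[L_l|\sigma]$. The Bakry–Émery criterion and Herbst's argument [BGL, Chapter 5] give, for all real $h$,
$$\mathbb E[e^{h(L_l-b_l(\sigma))}|\sigma]\le e^{2h^2VN},\qquad\operatorname{Var}(L_l|\sigma)\le4VN.\tag{5}$$

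**Derivatives.** Let a dot denote a derivative in $t$ or in $\delta_l$. Differentiating the recursion, and then integrating by parts in (4), gives
$$\dot\Lambda_P=\mathbb E[(\omega-v)\cdot\dot v]=-\sum_jw_j\mathbb E[\nabla X_j\cdot\dot v].$$
We have $|\mathbb E[\Psi(\sigma)|\mathcal F_j]|^2=N\mathbb E[\xi(R_j)|\mathcal F_j]$ and $(a_lm_j)\cdot(\dot a_lm_j)=N\dot\delta_l\cdot\bar R_j$. Therefore
$$-\frac1N\partial_t\Lambda_P=\sum_{j=1}^nw_j\mathbb E\xi(R_j),\qquad-\frac1N\nabla_{\delta_l}\Lambda_P=\sum_{j=l}^nw_jp_j.\tag{6}$$

The quantity that controls the overlaps is
$$\Delta=\frac1N\max_{1\le l\le n}\mathbb E|L_l-\mathbb EL_l|.$$

**Lemma 2.** *Let $2\le l\le n$, and suppose that $\delta_l\succeq\eta I$ with $\eta>0$. Then*
$$\mathbb E|R_{l-1}-\bar R_{l-1}|^2\le2Dd_l+\frac D{\eta\zeta_1^2N},\tag{7}$$
$$\mathbb E|\delta_l\cdot(\bar R_{l-1}-p_{l-1})|\le2|\delta_l|d_l+\frac{2\Delta}{\zeta_1^2}.\tag{8}$$

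*Proof.* All derivatives in this proof are in $z_l$. Given $\mathcal F_{l-1}$, the density of $z_l$ is proportional to $e^{-U}$, where $U=|z_l|^2/2-\zeta_lX_l$.

For (7), integration by parts gives $\int\nabla^2U\,e^{-U}=\int\nabla U\otimes\nabla U\,e^{-U}\succeq0$. Hence $\zeta_l\mathbb E[\nabla^2X_l|\mathcal F_{l-1}]\preceq I$.

On the other hand, $\nabla^2X_n=\operatorname{Cov}(a_l\sigma|\mathcal F_n)$, and for $l<j\le n$,
$$\nabla^2X_{j-1}=\mathbb E[\nabla^2X_j|\mathcal F_{j-1}]+\zeta_j\operatorname{Cov}(a_lm_j|\mathcal F_{j-1}).$$
By induction, $\nabla^2X_l\succeq\zeta_1\operatorname{Cov}(a_l\sigma|\mathcal F_l)$. Thus
$$\mathbb E[\operatorname{Cov}(\sigma|\mathcal F_l)|\mathcal F_{l-1}]\preceq(2\eta\zeta_1^2)^{-1}I,$$
an analogue of the covariance bound in Eldan's stochastic localization. So $\Sigma=\operatorname{Cov}(\sigma|\mathcal F_{l-1})$ satisfies
$$\mathbb E\|\Sigma\|_{\rm op}\le(2\eta\zeta_1^2)^{-1}+Nd_l .$$
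With $m=m_{l-1}$, write $N(R_{l-1}-\bar R_{l-1})=(\sigma-m)\sigma'^\top+m(\sigma'-m)^\top$. The two terms are conditionally orthogonal, and each has conditional second moment at most $DN\|\Sigma\|_{\rm op}$. This proves (7).

For (8), let $Y=\mathbb E[L_l-L_{l-1}|\mathcal F_{l-1}]$. This is the relative entropy of the conditional law of $z_l$ with respect to $\gamma$. By integration by parts, that law has mean $\zeta_la_lm_{l-1}$.

Relative entropy with respect to $\gamma$ is at least half the squared norm of the mean. By the Gaussian logarithmic Sobolev inequality, it is at most half the relative Fisher information, which here is $\frac12\zeta_l^2\mathbb E[|a_lm_l|^2|\mathcal F_{l-1}]$. Hence
$$\delta_l\cdot\bar R_{l-1}\le\frac Y{N\zeta_l^2}\le\delta_l\cdot\mathbb E[\bar R_l|\mathcal F_{l-1}].$$
The expected gap between the two bounds is at most $|\delta_l|d_l$. Since $\mathbb E|Y-\mathbb EY|\le2N\Delta$, we obtain (8). ∎

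## 4. An approximate equation

Fix an integer $K\ge3$. If $\xi$ is not a polynomial, we use in Section 3 a truncation $\xi_K$ of its series with $\|\xi-\xi_K\|\le1/K$. This changes $F_P$ by at most $t/K$, by Gaussian interpolation, and changes residuals by at most $1/K$. Both errors are absorbed in Lemma 3.

Let $r=D(D+1)/2$. Fix a basis $e_1,\dots,e_r$ of the symmetric matrices with $e_i\succeq I$. Set
$$n=K(r+1),\qquad\eta=K^{-2},\qquad\zeta_1=\frac1{2n},\qquad\zeta_l=\frac{l-1}n\quad(l\ge2).$$
Divide the levels into $K$ blocks $I_j=\{l_j,\dots,l_j+r\}$, where $l_j=(j-1)(r+1)+1$.

For $q\in\mathcal Q_2$, let $\bar q_j$ be its average on the $j$-th interval $[\frac{j-1}K,\frac jK)$, and let $\bar q_0=0$. Choose
$$\delta_{l_j}=\bar q_j-\bar q_{j-1}+\eta I,\qquad\delta_{l_j+i}=\eta e_i\quad(1\le i\le r).\tag{9}$$
With these parameters, define $u_P(t,q)=-\Lambda_P/N$. By (6),
$$\nabla u_P=K\sum_{l\in I_j}w_lp_l\quad\text{on the $j$-th interval}.\tag{10}$$
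For $j\ge2$, this is the average $\bar p_j$ of $p_l$ over $I_j$. For $j=1$, it lies between $0$ and $\bar p_1$. Hence $u_P$ is admissible.

**Lemma 3.** *For all $N$ and $P$:*

1. $|u_P-F_P|\le C(1+T)K^{-1/2}$ *on* $\Omega_T$.
2. $0\le\min_{A\in\mathcal A}u_{P|A}-u_P\le2nN^{-1}\log|\mathcal A|$ *for every finite Borel partition* $\mathcal A$.
3. $|\operatorname{Res}u_P|\le C(K^{-1/2}+K^2N^{-1/2}+K^4\Delta)$ *at every* $(t,q)$ *with* $t>0$.

*Proof.* 1. We have $\int X_1d\gamma=-NF_P(t,\tilde q)$, where $\tilde q=\delta_1+\dots+\delta_l$ on $[\frac{l-1}n,\frac ln)$. Gaussian concentration gives
$$0\le X_0-\int X_1d\gamma\le\zeta_1N(t\|\xi\|+|\delta_1|),$$
and $|\delta_1|\le\sqrt KT+C$.

On the $j$-th interval, $|\tilde q-\bar q_j|\le C/K$. If $j<K$, we also have $|q-\bar q_j|\le\operatorname{tr}q(\frac jK)-\operatorname{tr}q(\frac{j-1}K)$ there. Summing, and treating the last interval separately, gives
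$$\|q-\tilde q\|_1\le\frac CK+C\int_{1-1/K}^1|q|\le C(1+T)K^{-1/2}.$$
Now apply (1).

2. The quantity $\Lambda_P$ is increasing in $P$. Since $y\mapsto y^{\zeta_l/\zeta_{l+1}}$ is subadditive, backward induction shows that $e^{\zeta_lX_{l-1}}$ is subadditive in $P$. Take $l=1$.

3. Fix $2\le j\le K-1$, and let $s_j=\sum_{l\in I_j}d_{l+1}$. Then $\sum_js_j\le1$. For $l,l'\in I_j$ we have $\mathbb E|\bar R_l-\bar R_{l'}|\le2\sqrt{s_j}$. Applying (8) at level $l_j+i$ gives
$$\mathbb E|e_i\cdot(\bar R_{l_j+i-1}-p_{l_j+i-1})|\le C(s_j+K^4\Delta).$$
The $e_i$ form a basis, so $\mathbb E|\bar R_l-\bar p_j|\le C(\sqrt{s_j}+K^4\Delta)$ for all $l\in I_j$. Adding (7),
$$\mathbb E|R_l-\bar p_j|\le C(\sqrt{s_j}+K^2N^{-1/2}+K^4\Delta).$$

By (6) and (10), block $j$ contributes $n^{-1}\sum_{l\in I_j}\mathbb E[\xi(R_l)-\xi(\bar p_j)]$ to the residual. The first and last blocks contribute at most $C/K$. We conclude because $\xi$ is Lipschitz on the unit ball and $K^{-1}\sum_j\sqrt{s_j}\le K^{-1/2}$. ∎

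Parts 1 and 2 give, on $\Omega_T$ and for every $K\ge3$,
$$0\le\min_{A\in\mathcal A}F_{P|A}-F_P\le C(1+T)K^{-1/2}+CKN^{-1}\log|\mathcal A|.\tag{11}$$

## 5. Cutting the configuration space

Fix $K$, $T'$ and $\kappa\in(0,1)$. We now let the exponents vary. We parametrize them by
$$c_l=\zeta_l^{-1}-\zeta_{l+1}^{-1}\in(0,\infty),\qquad1\le l\le n,$$
and write $\theta=(t,\delta,c)$. Let $c^\circ$ correspond to the exponents of Section 4.

Let $\Theta$ be the set of $\theta$ such that $(t,\delta)$ comes from a point of $\Omega_{T'}$ through (9), and $c_l^\circ/2\le c_l\le2c_l^\circ$ for all $l$. This is a bounded finite-dimensional set that does not depend on $N$. Fix a constant $V$ that is valid on all of $\Theta$.

Call $P$ *regular* if $\Delta\le\kappa$ at every $\theta\in\Theta$ with $c=c^\circ$.

We need a variational formula for $\Lambda_P$. Write $\mathrm{KL}(\rho|\nu)=\int\log\frac{d\rho}{d\nu}\,d\rho$. Let $\rho$ be a law of $(\omega,\sigma)$ with $\mathrm{KL}(\rho|\gamma\otimes P)<\infty$, and let $\rho_l$ be its marginal on $(\omega_1,\dots,\omega_l)$. Define
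$$J_\theta(\rho)=\int X_{n+1}d\rho-\mathrm{KL}(\rho|\gamma\otimes P)-\sum_{l=1}^nc_l\,\mathrm{KL}(\rho_l|\gamma).$$
The $X_l$ grow at most linearly in $\omega$, so all integrals here are finite. Since $1+\sum_{l\ge j}c_l=1/\zeta_j$, we have $L_{n+1}+\sum_lc_lL_l=X_{n+1}-X_0$. Therefore
$$J_\theta(\rho)=\Lambda_P(\theta)-\mathrm{KL}(\rho|\pi)-\sum_{l=1}^nc_l\,\mathrm{KL}(\rho_l|\pi_l).\tag{12}$$
In particular, $\Lambda_P(\theta)=\sup_\rho J_\theta(\rho)$. Likewise, $\Lambda_{P|A}(\theta)$ is the supremum of the same functional over those $\rho$ for which $\sigma\in A$ almost surely.

**Lemma 4 (cutting).** *There are $\tau>0$ and $N_0$, independent of $P$, with the following property. If $N\ge N_0$ and $P$ is not regular, then there are a Borel partition $B_N=A_+\cup A_-$ into sets of positive mass and points $\theta_\pm\in\Theta$ such that*
$$\Lambda_{P|A_\pm}(\theta_\pm)\le\Lambda_P(\theta_\pm)-\tau N .$$

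*Proof.* Choose $\theta=(t,\delta,c^\circ)$ and $l$ such that $L=L_l$ satisfies $\mathbb E|L-\mathbb EL|>\kappa N$. Throughout, $\pi$ and $\mathbb E$ refer to this $\theta$. Put $\beta(\sigma)=b_l(\sigma)-\mathbb EL$.

*Step 1: both tails of $\beta$ have probability bounded below.* By (5), for large $N$,
$$\mathbb E|\beta|\ge\kappa N-2\sqrt{VN}\ge\kappa N/2.$$
Since $\mathbb E\beta=0$, its positive and negative parts both have mean at least $\kappa N/4$.

Next, $\mathbb Ee^{-L}=1$. Jensen's inequality gives $\int L\,d\gamma\le0$, so Gaussian concentration gives $\mathbb Ee^L=\int e^{2L}d\gamma\le e^{8VN}$. As $\log^2$ is concave on $[e,\infty)$,
$$\mathbb E\beta^2\le\mathbb EL^2\le\log^2(e+\mathbb Ee^{|L|})\le(10VN)^2.$$
By the Cauchy–Schwarz inequality, the events $G_\pm=\{\pm\beta\ge\kappa N/8\}$ satisfy
$$\pi(G_\pm)\ge\big(\kappa/(80V)\big)^2.$$

*Step 2: perturbing one parameter.* Let $h=\min(\kappa/(64V),\min_jc_j^\circ/2)$. Obtain $\theta_\pm=(t,\delta,c^\pm)$ from $\theta$ by replacing $c_l^\circ$ with $c_l^\circ\mp h$. Then $J_{\theta_\pm}(\rho)=J_\theta(\rho)\pm h\,\mathrm{KL}(\rho_l|\gamma)$. Also $\mathrm{KL}(\rho_l|\gamma)=\mathrm{KL}(\rho_l|\pi_l)+\int L\,d\rho$. So (12) gives
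$$J_{\theta_\pm}(\rho)=\Lambda_P(\theta)\pm h\int L\,d\rho-\mathrm{KL}(\rho|\pi)-\sum_jc_j^\pm\,\mathrm{KL}(\rho_j|\pi_j).\tag{13}$$

Take $\rho=\pi(\cdot\,|G_\pm)$. Each relative entropy in (13) is then at most $-\log\pi(G_\pm)$. Hence, for a constant $C'$ independent of $N$ and $P$,
$$\Lambda_P(\theta_\pm)\ge\Lambda_P(\theta)\pm h\,\mathbb EL+h\kappa N/8-C'.\tag{14}$$

*Step 3: the cut.* Let $A_+=\{\beta\le0\}$ and $A_-=\{\beta>0\}$. Both have positive mass by Step 1.

Consider (13) for $\rho$ carried by $\{\sigma\in A_\pm\}$. Drop the last sum, which is nonnegative, and apply the Gibbs variational inequality. Then use (5) and the fact that $\pm\beta\le0$ on $A_\pm$. This gives
$$\Lambda_{P|A_\pm}(\theta_\pm)\le\Lambda_P(\theta)+\log\mathbb E[\mathbf 1_{A_\pm}(\sigma)e^{\pm hL}]\le\Lambda_P(\theta)\pm h\,\mathbb EL+2h^2VN .$$
Since $2h^2V\le h\kappa/32$, comparison with (14) proves the lemma with $\tau=h\kappa/16$. ∎

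**Lemma 5 (regular partitions).** *For every $\Gamma>0$ there is $M$ with the following property. For every $N\ge N_0$ and every probability measure $P$ on $B_N$, there is a Borel partition into at most $M$ sets $A$, for each of which either $P|A$ is regular or $P(A)\le e^{-\Gamma N}$.*

*Proof.* For every nonzero finite measure $P'$ and every $c\in(0,\infty)^n$, Jensen's inequality gives
$$-V/2\le N^{-1}\big(\Lambda_{P'}(\theta)-\log P'(B_N)\big)\le0.\tag{15}$$
This function of $\theta$ is Lipschitz in $(t,\delta)$ by (6). It is convex in $c$, because $J_\theta$ is affine in $c$. A bounded convex function on $(0,\infty)^n$ is Lipschitz on each compact subset, with a constant depending only on the bound and the subset. So $\Lambda_{P'}/N$ is Lipschitz on $\Theta$, uniformly in $N$ and $P'$.

We can therefore fix a finite set $\Theta'\subset\Theta$ such that every $\theta\in\Theta$ has a point $\theta'\in\Theta'$ with $|\Lambda_{P'}(\theta)-\Lambda_{P'}(\theta')|\le\tau N/4$ for all $N$ and $P'$. Define
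$$\Phi(A)=\frac1N\sum_{\theta'\in\Theta'}\Lambda_{P|A}(\theta').$$

Start from $B_N$, for which $\Phi\le0$. Whenever a current piece $A$ has mass greater than $e^{-\Gamma N}$ and $P|A$ is not regular, cut it by applying Lemma 4 to $P|A$.

On passing to either child, no term of $\Phi$ increases, and one term decreases by at least $\tau/2$. By (15), any piece that is cut has $\Phi(A)\ge-|\Theta'|(\Gamma+V)$. So the binary tree of cuts has depth at most $1+2|\Theta'|(\Gamma+V)/\tau$. This bounds the number of pieces. ∎

## 6. Proof of Theorem 1

**(a)** We may assume $\varepsilon<1$. Take $T'$ from Lemma 1. Apply Lemma 5 with a large $K$ and with
$$\kappa=K^{-5},\qquad\Gamma=1/\varepsilon+T(1+\|\xi\|)+2.$$
Let $N\ge\max(N_0,K^5)$.

Call a piece *large* if $P(A)>e^{-\Gamma N}$. For a large piece, $P|A$ is regular, so Lemma 3 gives $|\operatorname{Res}u_{P|A}|\le CK^{-1/2}$ on $\Omega_{T'}$. Lemma 1 and part 1 of Lemma 3 then give, on $\Omega_T$,
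$$|F_{P|A}-S_t\psi_{P|A}|\le C(1+T')^2K^{-1/2}.$$
We choose $K$ so that the right side is at most $\varepsilon/2$, and so that the right side of (11) is at most $\varepsilon/2$ for all large $N$.

For any other piece, $F_{P|A}\ge\Gamma$ by (1). Also $S_t\psi_{P|A}\ge\Gamma$, by Lemma 1 with the constant function $u=\Gamma$. But $F_P\le T(1+\|\xi\|)\le\Gamma-2$ on $\Omega_T$. So both $\min_AF_{P|A}$ and $\min_AS_t\psi_{P|A}$ are attained at large pieces. Together with (11), this proves (a).

**(b)** Fix $(t,q)\in\Omega_T$. In the partition just constructed, let $A$ minimize $F_{P|A}(t,q)$. Since $\psi_P\le\psi_{P|A}$, the first assertion of Lemma 1 applies to $f=S_t\psi_P$ and $u=u_{P|A}$. It follows that
$$S_t\psi_P(q)\le F_P(t,q)+o(1),\tag{16}$$
uniformly in $P$ and on $\Omega_T$. Multiplying $P$ by a constant shifts both sides equally. So (16) holds uniformly over all nonzero finite measures.

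Apply (16) to each piece of an arbitrary partition with $|\mathcal A|\le M_N$, and then use (11). This gives
$$\min_AS_t\psi_{P|A}\le\min_AF_{P|A}+o(1)\le F_P+o(1).$$
Part (a) supplies partitions that attain the reverse inequality. ∎

**Remark.** Suppose that a group of orthogonal maps $\sigma\mapsto\sigma O$ preserves $P$ and is transitive on its support. Then each $b_l$ is constant on the support, so (5) gives $\Delta\le2\sqrt{V/N}$, and no cut is needed. This recovers [M1, Theorem 1.1] without using the Parisi formula.

## 7. Proof of Theorem 2

### 7.1 Concavity

For every $P$ and every finite $E\subset\mathbb R_+$, the function $\psi_P$ is concave on the simplex of probability measures on $E$. The argument is that of Auffinger and Chen [AC].

Let $b=\max E$, let $\nu$ have support $E$, and put $\zeta(s)=\nu([0,s])$. By the Cole–Hopf transformation, $-N\psi_P(\nu)=U(0,0)$, where $U$ solves, on $[0,b]\times\mathbb R^N$,
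$$\partial_sU+\operatorname{tr}\nabla^2U+\zeta(s)|\nabla U|^2=0,\qquad U(b,x)=\log\int e^{x\cdot\sigma-b|\sigma|^2}dP(\sigma).$$
Let $W$ be a Brownian motion in $\mathbb R^N$. Itô's formula gives
$$U(0,0)=\sup_\alpha\mathbb E\Big[U\Big(b,\sqrt2W_b+2\int_0^b\zeta(s)\alpha_s\,ds\Big)-\int_0^b\zeta(s)|\alpha_s|^2ds\Big].$$
The supremum is over bounded progressively measurable controls, and is attained by the feedback control $\nabla U$. Since $U(b,\cdot)$ is convex, each expression in the supremum is convex in $\nu$. Concavity of $\psi_P$ on the closed simplex follows by continuity.

### 7.2 Proof of (a)

Both sides are 1-Lipschitz in $q\in\mathcal Q_1$, so we may take $q$ bounded and $t>0$. The supremum in (3) can then be restricted to an $L^1$-compact set of paths. So pointwise convergence of 1-Lipschitz initial conditions implies convergence of (3). By (16), $\liminf F_{P_N}(t,q)\ge S_t\psi(q)$.

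For the converse, fix $\varepsilon>0$ and take the partitions $(A_N^a)_{a\le M}$ of Theorem 1(a). Pass to a subsequence realizing the limit superior. By equicontinuity, we may assume that each $\psi_{P_N|A_N^a}$ either tends to $+\infty$ or converges pointwise to a function $\psi_a$. Discard the indices of the first kind. By (11) and Theorem 1(a),
$$\psi=\min_a\psi_a,\qquad\limsup_NF_{P_N}(t,q)\le\min_aS_t\psi_a(q)+\varepsilon.\tag{17}$$

For a measure $\nu$ with quantile function $q_\nu$, let $\mathcal T(\nu)=t\int\xi^\#((q_\nu-q)/t)$. The monotone coupling is optimal for a convex cost of the difference. So $\mathcal T(\nu)$ is an optimal transport cost, and is therefore convex in $\nu$.

For each $a$, choose a finitely supported $\nu_a$ with
$$\psi_a(\nu_a)-\mathcal T(\nu_a)\ge S_t\psi_a(q)-\varepsilon.$$
Let $E$ be the union of their supports, and let $\operatorname{Ent}$ be the Shannon entropy on $E$. Choose $\varepsilon'>0$ with $\varepsilon'\log|E|\le\varepsilon$.

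Let $\nu_*$ maximize $G=\psi-\mathcal T+\varepsilon'\operatorname{Ent}$ over the probability measures on $E$. The function $\psi-\mathcal T$ is Lipschitz, while the entropy has infinite inward slope at the boundary. So $\nu_*$ lies in the open simplex.

Choose $a$ with $\psi_a(\nu_*)=\psi(\nu_*)$, and take a supporting affine function of the concave function $\psi_a$ at $\nu_*$. This affine function also lies above $\psi$ and touches it at $\nu_*$. Since $\psi$ is differentiable there, it is the tangent of $\psi$. Thus
$$\psi_a(\nu)-\psi(\nu)=o(|\nu-\nu_*|).$$

The concave function $G_a=\psi_a-\mathcal T+\varepsilon'\operatorname{Ent}$ therefore satisfies $G_a(\nu)\le G_a(\nu_*)+o(|\nu-\nu_*|)$. By concavity, it is maximal at $\nu_*$. Hence
$$S_t\psi_a(q)-\varepsilon\le G_a(\nu_a)\le G_a(\nu_*)=G(\nu_*)\le S_t\psi(q)+\varepsilon.$$
By (17), $\limsup F_{P_N}(t,q)\le S_t\psi(q)+3\varepsilon$. ∎

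### 7.3 Proof of (b)

Let $\psi_0$ be the initial condition of one uniform $\pm1$ spin. Its value at the constant path $s$ is
$$\varphi(s)=s-\mathbb E\log\cosh(\sqrt{2s}\,g),$$
where $g$ is a standard Gaussian. The inequalities $\frac{x^2}2-\frac{x^4}{12}\le\log\cosh x\le\frac{x^2}2-\frac{x^4}{12}+\frac{x^6}{45}$ give
$$s^2-\tfrac83s^3\le\varphi(s)\le s^2.\tag{18}$$

Let $P^0_N$ be uniform on $\{-1,1\}^N$, and let $P^1_N$ be the point mass at $(1,\dots,1)$. Let $P^{1/2}_N$ be uniform on the configurations whose first $\lfloor N/2\rfloor$ coordinates equal $1$. These are product measures. Their initial conditions converge, respectively, to
$$\psi_0,\qquad\psi_1(q)=\int q,\qquad\psi_{1/2}=\tfrac12(\psi_0+\psi_1).$$
With $\lambda=t\xi(1)$, define probability measures
$$P_N\propto P_N^1+e^{-\lambda N}P_N^0,\qquad P_N'\propto P_N^1+e^{-\lambda N}P_N^0+e^{-\lambda N/2}P_N^{1/2}.$$

The proof of (11) applies to any finite sum of measures. Since $\lambda/2+\psi_{1/2}$ is the average of $\psi_1$ and $\lambda+\psi_0$, both sequences have the limiting initial condition $\min(\psi_1,\lambda+\psi_0)$.

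We have $F_{P_N^1}(t,0)=\lambda$ and $F_{P_N^0}\ge0$. So $F_{P_N}(t,0)\to\lambda$.

Part (a) applies to $P_N^{1/2}$, because $\psi_{1/2}$ is smooth in the weights. In (3) with $q=0$, we may restrict to $q'\le t\xi'(1)$. For such $q'$, monotonicity and (18) give $\psi_0(q')\le t^2\xi'(1)^2$. Also $s/2-t\xi^\#(s/t)\le t\xi(1/2)\le\lambda/4$ for every $s$. Therefore
$$\limsup_NF_{P_N'}(t,0)\le\frac\lambda2+S_t\psi_{1/2}(0)\le\frac{3\lambda}4+\frac{t^2\xi'(1)^2}2<\lambda .\qquad∎$$

## 8. Proof of Theorem 3

The model is a four-layer Boltzmann machine with two competing phases. The comparison principle allows us to average the two phases at an intermediate time. This lowers the viscosity solution below the free energy. The mechanism is related to the known difference between minimax and viscosity solutions of non-convex equations; see [W].

**The model.** Put
$$t=\tfrac1{100},\qquad\alpha=2t,\qquad w=2t^2,\qquad k=10^{12},\qquad D=2k+2.$$
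Let $\mu$ be the law of $D^{-1/2}(\tau^1,\tau^2,s^1,s^2)$, where all coordinates are independent. The vectors $s^1,s^2$ are uniform on $\{-1,1\}^k$. Each $\tau^j$ takes the values $0$ and $1$ with probabilities proportional to $e^{-kw}$ and $1$.

Let $A_j$ be $D$ times the orthogonal projection onto the coordinates of $s^j$. For a $D\times D$ matrix $a$ and $j=1,2$, let $x_j(a)=Da_{jj}$. Define
$$\xi(a)=k\alpha\,x_1(a)x_2(a)+x_1(a)\,A_1\cdot a+x_2(a)\,A_2\cdot a .$$
This is a quadratic polynomial in the diagonal entries with nonnegative coefficients, so it has the form required in Section 1.1.

At size $N$, a configuration consists of $\tau^j\in\{0,1\}^N$ and $s^j\in\{-1,1\}^{kN}$. The Hamiltonian can be realized with independent standard Gaussians as
$$H_N=\sqrt{\frac{k\alpha}N}\sum_{i,i'\le N}g_{ii'}\tau_i^1\tau_{i'}^2+\frac1{\sqrt N}\sum_{j=1}^2\ \sum_{i\le N,\ i'\le kN}g^j_{ii'}\tau_i^js_{i'}^j .$$

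**Step 1: a lower bound on the free energy.** Fix $\tau=(\tau^1,\tau^2)$, and let $\rho_j$ be the fraction of ones in $\tau^j$. The probability of $\tau$ is at most $e^{-Nkw(2-\rho_1-\rho_2)}$.

Let $Z_\tau$ be the average of $\exp(\sqrt{2t}H_N-Nt\xi(R(\sigma,\sigma)))$ over $s^1,s^2$. Each spin of $s^j$ sees an independent Gaussian field of variance $2t\rho_j$. Hence
$$\mathbb E\log Z_\tau=-Nk\big[t\alpha\rho_1\rho_2+\varphi(t\rho_1)+\varphi(t\rho_2)\big].$$
Each $\log Z_\tau$ is a $\sqrt{3Nk}$-Lipschitz function of the Gaussians, and there are $4^N$ values of $\tau$. Gaussian concentration therefore gives
$$\mathbb E\max_\tau(\log Z_\tau-\mathbb E\log Z_\tau)\le N\sqrt{6k\log4}\le3N\sqrt k .$$
With $\rho=\rho_1+\rho_2$, inequality (18) gives
$$w(2-\rho)+t\alpha\rho_1\rho_2+\varphi(t\rho_1)+\varphi(t\rho_2)\ge t^2(4-2\rho+\rho^2)-\tfrac{16}3t^3\ge3t^2-\tfrac{16}3t^3.$$
We bound the sum over $\tau$ by $4^N$ times its largest term. For every $N$, this yields
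$$F_{\mu^{\otimes N}}(t,0)\ge k\big(3t^2-\tfrac{16}3t^3\big)-3\sqrt k-\log4.\tag{19}$$

**Step 2: the two phases.** Write $f(s,q)=S_s\psi_\mu(q)$. Let $\mu_1$ and $\mu_2$ be the restrictions of $\mu$ to $\{(\tau^1,\tau^2)=(1,0)\}$ and $\{(\tau^1,\tau^2)=(0,1)\}$. Then $\psi_\mu\le\psi_{\mu_j}$.

Let $\chi_j=u_{\mu_j}(0,\cdot)$ be the smooth approximation of $\psi_{\mu_j}$ from Section 4, with $N=1$. Under $\mu_j$, the coordinates $\tau^1,\tau^2$ are deterministic. So (10) gives
$$x_i(\nabla\chi_j)=\mathbf 1_{\{i=j\}}\quad\text{on }[1/K,1).\tag{20}$$
On this interval, therefore, $\xi(\nabla\chi_j)=A_j\cdot\nabla\chi_j$.

It follows that the admissible function $(s,q)\mapsto\chi_j(q+sA_j)$ has residual $O(1/K)$. Apply Lemma 1 and let $K\to\infty$, using part 1 of Lemma 3. We obtain
$$f(s,q)\le\psi_{\mu_j}(q+sA_j)\qquad\text{for all }s,q\text{ and }j=1,2.\tag{21}$$

**Step 3: averaging the phases at time $t/2$.** Define the admissible function
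$$u(s,q)=\frac{k\alpha s}4+\frac12\sum_{j=1}^2\chi_j\Big(q+\frac t2A_j+\frac s2(A_1+A_2)\Big).$$
By (20), $x_1(\nabla u)=x_2(\nabla u)=\frac12$ on $[1/K,1)$. On this interval,
$$\xi(\nabla u)=\frac{k\alpha}4+\frac12(A_1+A_2)\cdot\nabla u .$$
Thus $\operatorname{Res}u=O(1/K)$. By (21), $u(0,\cdot)\ge f(t/2,\cdot)-O(K^{-1/2})$ on bounded sets.

Apply Lemma 1 to $u$ and the viscosity solution $f(t/2+\cdot\,,\cdot)$. Evaluate at $(s,q)=(t/2,0)$ and let $K\to\infty$. This gives
$$f(t,0)\le\frac{k\alpha t}8+\frac12\psi_{\mu_1}\Big(\frac{3t}4A_1+\frac t4A_2\Big)+\frac12\psi_{\mu_2}\Big(\frac t4A_1+\frac{3t}4A_2\Big).$$
For constant paths,
$$\psi_{\mu_j}(aA_1+bA_2)=-\log\mu_j(B_1)+k\varphi(a)+k\varphi(b),$$
and $\mu_j(B_1)\ge e^{-kw}/4$. By (18),
$$f(t,0)\le kt^2\Big(\frac14+2+\frac9{16}+\frac1{16}\Big)+\log4=\frac{23}8kt^2+\log4.\tag{22}$$

**Conclusion.** Subtracting (22) from (19),
$$F_{\mu^{\otimes N}}(t,0)-f(t,0)\ge kt^2\Big(\frac18-\frac{16t}3\Big)-3\sqrt k-2\log4\ge7\cdot10^6-3\cdot10^6-3>1.\qquad∎$$

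## References

- [AC] A. Auffinger, W.-K. Chen, The Parisi formula has a unique minimizer, *Comm. Math. Phys.* 335 (2015).
- [AL] P. M. Aronow, P. Lopatto, Quantitative Parisi formulas and fluctuations in the Sherrington–Kirkpatrick model, arXiv:2609.09103.
- [BGL] D. Bakry, I. Gentil, M. Ledoux, *Analysis and Geometry of Markov Diffusion Operators*, Springer, 2014.
- [BM] J. Boursier, J.-C. Mourrat, Free energy of non-convex multi-species Ising spin glasses with external fields, arXiv:2610.18350.
- [C] H.-B. Chen, Free energy of spherical vector spin glasses, arXiv:2611.00710.
- [CHI] H.-B. Chen, F.-H. Ho, V. Issa, A formula for the free energy of non-convex vector spin glasses, arXiv:2610.18744.
- [CIM] H.-B. Chen, V. Issa, J.-C. Mourrat, Free energy of non-convex multi-species spin glasses with centered Ising spins, arXiv:2606.16636.
- [CM1] H.-B. Chen, J.-C. Mourrat, On the free energy of vector spin glasses with nonconvex interactions, *Probab. Math. Phys.* 6 (2025).
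- [CM2] H.-B. Chen, J.-C. Mourrat, Free energy of non-convex multi-species spherical spin glasses, arXiv:2609.32710.
- [CX] H.-B. Chen, J. Xia, Hamilton–Jacobi equations from mean-field spin glasses, *Probab. Theory Related Fields* 192 (2025); arXiv:2201.12732.
- [Ho] F.-H. Ho, Convergence of the free energy of vector spin glasses with non-convex interactions, arXiv:2609.39307.
- [M1] J.-C. Mourrat, The Parisi formula is a Hamilton–Jacobi equation in Wasserstein space, *Canad. J. Math.* 74 (2022). Numbering follows the 2019 preprint.
- [M2] J.-C. Mourrat, Free energy upper bound for mean-field vector spin glasses, *Ann. Inst. H. Poincaré Probab. Statist.* 59 (2023).
- [MP] J.-C. Mourrat, D. Panchenko, Extending the Parisi formula along a Hamilton–Jacobi equation, *Electron. J. Probab.* 25 (2020); arXiv:1910.14482.
- [W] Q. Wei, Viscosity solution of the Hamilton–Jacobi equation by a limiting minimax method, *Nonlinearity* 27 (2014).
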